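\documentclass[12pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\R}{\mathbb R}
\newcommand{\tC}{\widetilde C}
\newcommand{\bx}{\mathbf x}
\newcommand{\bp}{\mathbf p}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
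\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Res}{Res}

\title[Refined open invariants of the projective plane]{Refined open Gromov--Witten invariants of the projective plane in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Open intersection numbers are the open Gromov--Witten invariants of a point. Alexandrov, Buryak and Tessler refined them by the number of boundary components. We construct refined invariants, in all genera and degrees, for the pair $(\CP^2,\RP^2)$. They are finite sums over real plane curves passing through points of a generic configuration. A curve that misses some of the real points is weighted by Wilson loops of $U(N)$ Yang--Mills theory on $\RP^2$, and the invariance follows from the Makeenko--Migdal equation. In genus $0$ we recover the Welschinger invariants. For configurations without real points we obtain invariant signed counts, and hence lower bounds, for real curves of positive genus. For example, at least $2^{2g+6}$ maximal real curves of genus $g$ and degree $g+5$ pass through any $2g+7$ generic pairs of conjugate points.
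\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a connected compact Riemann surface with $b\ge1$ boundary circles. Gluing $\Sigma$ to its mirror image gives a closed surface of genus $g=1-\chi(\Sigma)$. One has $b\le g+1$, and $b+g$ is odd. The moduli spaces of such surfaces have boundary of real codimension one, and this is the main obstacle to extracting numbers from them.

When the target is a point, the obstacle was overcome by R.~Pandharipande, J.~P.~Solomon and R.~J.~Tessler in genus $0$ \cite{PST24}, and by Solomon and Tessler in all genera (see \cite{Tes23}). The resulting open intersection numbers satisfy an analogue of Witten's conjecture \cite{BT17}. In \cite{ABT17}, A.~Alexandrov, A.~Buryak and Tessler separated the contributions of different $b$, found a matrix model for these refined numbers, and conjectured that it equals the Kontsevich--Penner model (see also \cite{Wan25}). Two features of their formulas will guide us. First, a graph contributes only if it has an odd number of special points on each boundary circle. Second, a Gaussian integral over $N\times N$ matrices attaches bands to the boundary, and the power of $N$ counts the boundary circles that result.

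The point is meant to be the first case of a theory for pairs $(X,L)$, where $L$ is a Lagrangian submanifold of $X$. The most classical pair is $(\CP^2,\RP^2)$. J.-Y.~Welschinger proved that the number of real rational plane curves through a generic real configuration of points is independent of the configuration, if a curve with $m$ solitary nodes is counted with the sign $(-1)^m$ \cite{Wel05}. These numbers are open Gromov--Witten invariants of genus $0$ \cite{Sol06}. In positive genus the same count does depend on the configuration \cite{IKS03}.

Invariants of positive genus are known in other situations: for real targets of odd complex dimension \cite{GZ18}, for Calabi--Yau threefolds \cite{ES19}, for del Pezzo surfaces whose real part has at least $g+1$ components \cite{Shu15}, and for curves of genus $1$ and $2$ with tangency conditions along a toric boundary \cite{IS23}. For general pairs there are operations on the chain level \cite{HH25}. For $(\CP^1,\RP^1)$ a formula in all genera was proposed in \cite{BNPT22}, and for Landau--Ginzburg targets we refer to \cite{TZ26,GKT26}. To our knowledge, no invariant count of plane curves of positive genus through generic points has been available. In this paper we construct one in every genus, together with its refinement by $b$.

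\subsection{Refined open invariants of the plane}

An \emph{oriented curve} is a reduced real plane curve $C$, with normalization $f\colon\tC\to\CP^2$, together with a compact subsurface $\Sigma\subset\tC$ without closed components such that
$$
\Sigma\cup\overline\Sigma=\tC,\qquad \Sigma\cap\overline\Sigma=\partial\Sigma=\tC(\R).
$$
The curve may be reducible or empty. We write $\chi=\chi(\Sigma)$ and denote by $b$ the number of circles of $\partial\Sigma$. Their images form a collection $\Gamma=f(\partial\Sigma)$ of oriented loops in $\RP^2$.

A \emph{configuration} $\bx$ of type $(k,l)$ consists of real points $x_1,\ldots,x_k$ and $l$ pairs of conjugate points of $\CP^2$. Let $I\subset[k]=\{1,\ldots,k\}$. We call the $l$ pairs and the points $x_i$, $i\in I$, \emph{marked}, and the remaining points \emph{free}. Suppose that $C$ passes through the marked points. A circle of $\partial\Sigma$ is \emph{odd} if either its image is contractible and it carries an odd number of marked points, or its image is non-contractible and it carries an even number. Denote by $\cC_d(\bx,I)$ the set of oriented curves of degree $d$ through the marked points such that
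$$
3d-\chi=|I|+2l
$$
and all circles of $\partial\Sigma$ are odd. For generic $\bx$ this set is finite. Its curves are nodal, are smooth at the marked points and miss the free points.

In Section~\ref{section:signs} we define a sign $\epsilon(C,\Sigma)=\pm1$. If all components of $\Sigma$ are planar, it is Welschinger's sign $(-1)^m$.

The free points enter through a matrix integral. Let $P\subset\RP^2\setminus\Gamma$ be a set of $r$ points, and choose a standard presentation
$$
\pi_1(\RP^2\setminus P)=\<\alpha,c_1,\ldots,c_r\mid\alpha^2=c_1\cdots c_r\>,
$$
where $c_j$ encircles the $j$th point. For $X_1,\ldots,X_r\in\mathfrak u(N)$ close to $0$, send $c_j$ to $e^{X_j}$ and $\alpha$ to the square root $A$ of $e^{X_1}\cdots e^{X_r}$ that is close to $1$. Every loop $\gamma$ then has a holonomy $\hol_\gamma$. Let $\Delta_j$ be the Laplacian in $X_j$ for the metric $-\tr XY$, and put
\begin{equation}\label{eq:weight}
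\<\Gamma\>_P:=\Delta_1\cdots\Delta_r\left[\det\left(\frac{1+\Ad_A}{2}\right)^{-1}\prod_{\gamma\in\Gamma}\tr\hol_\gamma\right]_{X_1=\cdots=X_r=0}.
\end{equation}
This is a polynomial in $N$, and $\<\Gamma\>_\emptyset=N^b$. It is a Taylor coefficient of a Wilson loop expectation in Yang--Mills theory on $\RP^2$, expanded at the trivial connection, for an area form concentrated at $P$.

\begin{theorem}\label{thm:main}
For all $d,k,l\ge0$ the polynomial
\begin{equation}\label{eq:Z}
Z_{d,k,l}(N):=\sum_{I\subset[k]}\ \sum_{(C,\Sigma)\in\cC_d(\bx,I)}\epsilon(C,\Sigma)\,2^{\frac{b-\chi}{2}}\,\<\Gamma\>_{\{x_i\,:\,i\notin I\}}
\end{equation}
does not depend on the generic configuration $\bx$ of type $(k,l)$.
\end{theorem}

For connected $\Sigma$ the power of two equals $2^{\frac{g+b-1}{2}}$. The same factor occurs in the combinatorial formula for a point \cite[Section~2.1]{ABT17}.

Define the \emph{refined open invariants} $\cW_{g,b,d}(k,l)\in\mathbb Q$, where $g=k+2l-3d+1$, by
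\begin{equation}\label{eq:log}
\log\sum_{d,k,l}Z_{d,k,l}(N)\,q^d\frac{s^kt^l}{k!\,l!}=\sum_{b,d,k,l}\cW_{g,b,d}(k,l)\,N^bq^d\frac{s^kt^l}{k!\,l!}.
\end{equation}

\begin{theorem}\label{thm:genus}
The number $\cW_{g,b,d}(k,l)$ vanishes unless $1\le b\le g+1$ and $b+g$ is odd. The number $\cW_{0,1,d}(k,l)$ is twice the Welschinger invariant.
\end{theorem}

\begin{example}
Let $(d,k,l)=(3,1,4)$. The smooth cubic through $\bx$ contributes $4N^2$ to \eqref{eq:Z} if $x_1$ lies on its oval, and $0$ otherwise. A rational cubic through the four pairs contributes $2(-1)^m(N\<\emptyset\>_{\{x_1\}}-N^2w^2)$, where $w=\frac32$ if $x_1$ lies inside a loop of this cubic and $w=\frac12$ otherwise. When $x_1$ enters such a loop, the first contribution grows by $4N^2$ and the second drops by $4N^2$.
\end{example}

If $k=0$, there are no free points, and we get a plain signed count. An irreducible real curve is called \emph{dividing} if it can be made into an oriented curve; this can then be done in two ways. It is called \emph{maximal} if $\tC(\R)$ consists of $g+1$ circles.

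\begin{corollary}\label{cor:bound}
Let $3d+g-1=2l$. Consider the irreducible dividing curves of degree $d$ and genus $g$ through $l$ generic pairs of conjugate points, such that $\tC(\R)$ consists of $b$ circles, all non-contractible in $\RP^2$. The sum of $\epsilon(C,\Sigma)$ over these curves and their two halves does not depend on the points. It equals $2^{-\frac{g+b-1}{2}}\cW_{g,b,d}(0,l)$. In particular, there are always at least $2^{-\frac{g+b+1}{2}}|\cW_{g,b,d}(0,l)|$ such curves.
\end{corollary}

The invariants are non-zero in every genus and for every number of boundary circles.

\begin{theorem}\label{thm:values}
Let $a,b\ge1$ and
$$
d=4a+b,\qquad g=2(a-1)(2a+b-1)+b-1,\qquad l=(a+1)(2a+b+1)-1.
$$
Then $\cW_{g,b,d}(0,l)=2^{\frac{g+b-1}{2}+l}$. Hence there are always at least $2^{l-1}$ curves as in Corollary~\ref{cor:bound}, and this bound is attained.
\end{theorem}

For $a=1$ these are the maximal curves of the abstract. For $a=b=1$ we recover the known Welschinger invariant $64$ of quintics through $7$ pairs of conjugate points.

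\begin{remark}
The idea that holomorphic curves with boundary on $L$ should be weighted by Wilson loops of a gauge theory on $L$ is due to E.~Witten \cite{Wit95}. For Calabi--Yau threefolds, T.~Ekholm and V.~Shende made it rigorous by matching wall-crossings with the skein relation \cite{ES19}. Our proof follows that strategy. The new observation is that, for a surface with point constraints and with the parity rule of \cite{Tes23,ABT17}, the relevant relation is the Makeenko--Migdal equation.
\end{remark}

\begin{remark}
We use no virtual fundamental chains, and we do not compare our numbers with a definition based on them. We also do not treat descendents, or the Kontsevich--Penner conjecture of \cite{ABT17}.
\end{remark}

\subsection{Organization of the paper}

In Section~\ref{section:signs} we define the signs and study their behaviour under elementary modifications. In Section~\ref{section:matrix} we derive a loop equation for the weights \eqref{eq:weight}. Theorems~\ref{thm:main} and~\ref{thm:genus} and Corollary~\ref{cor:bound} are proved in Section~\ref{section:invariance}. Section~\ref{section:values} contains the proof of Theorem~\ref{thm:values}.

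\section{Signs of real curves}\label{section:signs}

In Section~\ref{subsection:det} we orient the determinant line of a real line bundle that is non-orientable on every boundary circle. In Section~\ref{subsection:modifications} we compute the effect of two modifications at the boundary, and in Section~\ref{subsection:plane} we apply this to plane curves.

\subsection{Determinant lines}\label{subsection:det}

Here $\Sigma$ is any compact Riemann surface with boundary. It may be disconnected and may have closed components and interior nodes. Let $K$ be a real holomorphic line bundle on the double of $\Sigma$. We denote by $H^i(K)$ the real part of its cohomology and put
$$
\lambda(K):=\det H^0(K)\otimes\det H^1(K)^*.
$$
These lines are multiplicative in exact sequences. They form a line bundle over the base of any family, also when the curves acquire nodes \cite{KM76}. If $K$ is acyclic, then $\lambda(K)=\R$ canonically.

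A boundary circle is \emph{odd} if the real line bundle $K_\R$ is non-orientable on it, and \emph{even} otherwise. We call $K$ \emph{odd} if all circles are odd. We call $K$ \emph{almost odd} if exactly one circle is even and an orientation $\sigma$ of $K_\R$ over that circle has been chosen.

\begin{lemma}\label{lem:orientation}
For odd and almost odd bundles the line $\lambda(K)$ has an orientation with the following properties.
\begin{enumerate}
\item It is continuous in families of surfaces without boundary nodes.
\item It is multiplicative under disjoint unions. If $\Sigma$ is obtained by attaching a closed surface $S$ to a surface $\Sigma'$ at interior nodes $n_j$, then the isomorphism
$$
\lambda(K)\cong\lambda\big(K|_S(-\textstyle\sum n_j)\big)\otimes\lambda(K|_{\Sigma'})
$$
preserves orientations, where the first factor has its complex orientation.
\item Let $\Sigma$ be a disc. If $\deg K=-1$, the orientation is that of $\R$. If $\deg K=0$, it is given by the sections that are positive for $\sigma$.
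\end{enumerate}
\end{lemma}

\begin{proof}
We use the standard construction of orientations by linear gluing, see \cite[Section~8.1]{FOOO09}. Choose a collar of each boundary circle. Identify $K$ over it with the model bundle near the boundary of a disc, of degree $-1$ for an odd circle and of degree $0$ for the even one. Pinching the inner ends of the collars degenerates $\Sigma$ to a closed surface with these model discs attached. Orient the determinant line of the limit by (2) and (3), and transport the orientation back. At most one disc has odd index, so the order of the discs is irrelevant.

Up to homotopy, the only choice made is a sign in the identification of $K_\R$ with the model over each circle. On the even circle this sign is fixed by $\sigma$. On an odd circle it does not matter, because the model bundle is acyclic. So the orientation is well defined. The choices can be made continuously in a small family, and the complex orientation is continuous also when interior nodes form. This gives (1). Property (2) holds because the pinching takes place inside $\Sigma'$.
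\end{proof}

If $K$ is odd and acyclic, let $\sgn K=\pm1$ compare this orientation with the orientation of $\R$.

\begin{lemma}\label{lem:planar}
Let $\Sigma$ be smooth, connected and planar, and let $K$ be odd with $\chi(K)=0$. Then $K$ is acyclic and $\sgn K=1$.
\end{lemma}

\begin{proof}
If $\Sigma$ has $b$ boundary circles, then $\deg K=b-2$. A real section vanishes somewhere on each circle, so it is zero. Thus all bundles in the degeneration above are acyclic. The limit is acyclic too, since $S$ is a sphere and $K|_S(-\sum n_j)$ has degree $-1$. Its sign is $1$ by (2) and (3).
\end{proof}

\subsection{Two modifications}\label{subsection:modifications}

Let $\Sigma$ be smooth, let $K$ be almost odd, and let $y$ be a point of the even circle $\gamma$. We define a bundle $K'$ as the kernel of a map $\phi\colon K\to K_y$ in one of two ways.
\begin{itemize}
\item[(a)] Put $\phi(\rho)=\rho(y)$, so that $K'=K(-y)$.
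\item[(b)] Take another boundary point $y'$ and a real isomorphism $K_{y'}\cong K_y$, and put $\phi(\rho)=\rho(y)-\rho(y')$. If $y'\in\gamma$, we require $\sigma(y')=-\sigma(y)$.
\end{itemize}
In case (a) the bundle $K'$ is odd. In case (b) it is a line bundle on the surface obtained by identifying $y$ with $y'$. When this node is thickened to a band, $K'$ deforms to an odd bundle. For $y'\in\gamma$ this is true exactly when $\sigma(y')=-\sigma(y)$. In case (b) we orient $\lambda(K')$, and define $\sgn K'$, by continuity from these deformations.

\begin{lemma}\label{lem:modification}
Suppose that $H^1(K)=0$ and $H^0(K)=\R\rho$, where $\rho$ is a positive element of $\lambda(K)$. If $\phi(\rho)\ne0$, then $K'$ is acyclic and $\sgn K'$ is the sign of $\phi(\rho)$ with respect to $\sigma(y)$.
\end{lemma}

\begin{proof}
Orient $K_y$ by $\sigma(y)$. We show, without any assumption on the cohomology of $K$, that the isomorphism $\lambda(K)\cong\lambda(K')\otimes K_y$ preserves orientations. By Lemma~\ref{lem:orientation}(1) this statement is invariant under deformation of all the data. Pinch off the collars. By Lemma~\ref{lem:orientation}(2), the closed part and the discs that contain neither $y$ nor $y'$ give the same factor on both sides. So we may assume that $\Sigma$ is a disc with $\deg K=0$, together with a second disc with $\deg K=-1$ if $y'\notin\gamma$.

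Then $\rho$ is positive for $\sigma$ on the first disc and zero on the second. Hence $\phi(\rho)$ is positive in all cases. The bundle $K'$, or its deformation, lives on a disc or an annulus. It has sign $1$ by Lemma~\ref{lem:planar}.
\end{proof}

\subsection{The sign of a plane curve}\label{subsection:plane}

Let $(C,\Sigma)$ be an oriented curve, and let $\bp\subset\tC$ be the divisor of the marked points. Put
$$
K:=f^*K_{\CP^2}(\bp),\qquad \cN:=\omega_{\tC}\otimes f^*K_{\CP^2}^{-1}.
$$
A circle is odd for $K$ exactly when it is odd in the sense of the introduction. If $f$ is an immersion, $\cN$ is its normal bundle. We have $H^1(\cN)=0$ and $\dim H^0(\cN)=3d-\chi$. The bundle $K$ is Serre dual to $\cN(-\bp)$. Thus $K$ is acyclic if and only if the evaluation map
\begin{equation}\label{eq:evaluation}
H^0(\cN)\to H^0(\cN|_\bp)
\end{equation}
is an isomorphism. This holds for the curves in $\cC_d(\bx,I)$ when $\bx$ is generic. We define
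$$
\epsilon(C,\Sigma):=(-1)^m\sgn K,
$$
where $m$ is the number of solitary nodes of $C$, that is, of real nodes with conjugate branches. This sign is multiplicative over the irreducible components. By Lemma~\ref{lem:planar} it equals $(-1)^m$ when they are all planar.

Let $\cM$ be the space of triples $(f,\Sigma,\bp)$ with $\deg\bp=3d-\chi$ and $K$ odd. Let $\ev$ send a triple to the configuration $f(\bp)$.

\begin{lemma}\label{lem:jacobian}
Consider a point of $\cM$ at which $f$ is an immersion, or an immersion except for one unmarked ordinary cusp. Near this point, $\cM$ is a manifold of the same dimension as the target of $\ev$. It has a local orientation for which $\epsilon$ is the sign of the Jacobian of $\ev$, wherever $\epsilon$ is defined.
\end{lemma}

\begin{proof}
Deformations of $f$ are governed by the normal sheaf $\cN_f=f^*T\CP^2/T\tC$. Modulo torsion this is $\cN$, or $\cN$ twisted down by the cusp, so $H^1(\cN_f)=0$. This gives the first claim. The differential of $\ev$ is equivalent to the composition of the map
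$$
j\colon H^0(\cN_f)\to H^0(\cN),\qquad \xi\mapsto\xi\wedge df,
$$
with \eqref{eq:evaluation}. By Serre duality and Lemma~\ref{lem:orientation}(1), $\sgn K$ is the sign of the determinant of \eqref{eq:evaluation} for continuous local orientations. It remains to show that $(-1)^m\sign\det j$ is constant near our point.

Near an immersion $j$ is invertible. The parity of $m$ is constant there, because the total number of nodes is fixed and the parity of the number of crossings of $\Gamma$ is invariant under regular homotopy.

Near the cusp, which is real, write the family of maps as
$$
f(w)=(u_0+w^2,\ v_0+\mu w+\mu_2w^2+\mu_3w^3+\cdots),\qquad\mu_3\ne0.
$$
On the total space of the family, $\cN_f$ is the product of $\cN$ and the ideal $(w,\mu)$. Since $H^1(\cN_f)=0$, the cokernel of $j$ is the structure sheaf of $\{\mu=0\}$. So $\det j$ is $\mu$ times a unit. For $\mu\ne0$ the cusp becomes a node at $w^2\approx-\mu/\mu_3$, which is solitary exactly when $\mu/\mu_3>0$. Thus $(-1)^m$ and $\det j$ change sign together.
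\end{proof}

\section{Matrix integrals}\label{section:matrix}

In this section we check that the weights \eqref{eq:weight} are well defined and derive the identity that will cancel the wall-crossings. If $T$ runs over an orthonormal basis of $\mathfrak u(N)$, then
\begin{equation}\label{eq:casimir}
\sum_T\tr(TU)\tr(TV)=-\tr UV,\qquad\sum_T\tr(TUTV)=-\tr U\tr V.
\end{equation}

\subsection{The weights}

\begin{lemma}\label{lem:weights}
The number $\<\Gamma\>_P$ does not depend on the presentation of the fundamental group. It depends only on the free homotopy classes of the loops in $\RP^2\setminus P$, and it is a polynomial in $N$ with rational coefficients.
\end{lemma}

\begin{proof}
Let $r\ge1$. The fundamental group is free on $\alpha,c_1,\ldots,c_{r-1}$, so its space of representations is $U(N)^r$. The product Haar measure on this space does not depend on the free basis, since Nielsen moves preserve it. Near the trivial representation the holonomies $g_j=e^{X_j}$ are coordinates, and the density of the measure with respect to $\prod dg_j$ is $\det(1+\Ad_A)^{-1}$.

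Therefore, up to the factor $2^{N^2}$, \eqref{eq:weight} is the value on $\prod\tr\hol_\gamma$ of the distribution $\prod_j(\Delta\delta)(g_j)$, restricted to a neighbourhood of the trivial representation. Here $\delta$ is the delta function at $1\in U(N)$. The distribution $\Delta\delta$ is invariant under conjugation and inversion, and $c_j$ is determined by its puncture up to conjugation and inversion. This proves the independence. The homotopy invariance is clear.

Finally, put $Y=\log A$. Then $\log\det\frac{1+\Ad_A}{2}$ is a series in the expressions
\begin{equation}\label{eq:double trace}
\tr(\ad_Y^n)=\sum_{i=0}^n(-1)^i\binom ni\tr Y^{n-i}\tr Y^i .
\end{equation}
So the function in \eqref{eq:weight} is a series in traces of words in the $X_j$. Polynomiality follows from \eqref{eq:casimir}.
\end{proof}

\subsection{Loop equation}

Suppose that the loops of $\Gamma$ are immersed and have only transversal double points. Near a crossing $v$ choose coordinates $(z_1,z_2)$ in which the two branches are the positively oriented axes. Let $\Gamma_v$ be obtained by smoothing $v$ in accordance with the orientations. Let $P_{\pm\pm}$ be $P$ together with one point near $v$, whose coordinates have the indicated signs.

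The next lemma is an infinitesimal form of the Makeenko--Migdal equation \cite{MM79}, which was proved for Yang--Mills theory on compact surfaces in \cite{DGHK17}. In our setting it has a short direct proof.

\begin{lemma}\label{lem:MM}
We have $\<\Gamma\>_{P_{++}}-\<\Gamma\>_{P_{+-}}-\<\Gamma\>_{P_{-+}}+\<\Gamma\>_{P_{--}}=2\<\Gamma_v\>_P$.
\end{lemma}

\begin{proof}
Put the new point in the quadrant $+-$, which lies to the right of both branches. Use $v$ as the base point, and use a small positive loop around the new point as one of the generators. Let $e^X$ be its holonomy. Moving the point to the left of a branch is equivalent to inserting this loop into the branch. Let $\Psi(U,V)$ be the product of traces with $U$ and $V$ inserted at $v$ into the two branches. The left-hand side is obtained by replacing the product of traces in \eqref{eq:weight} with
$$
-\big(\Psi(e^X,e^X)-\Psi(e^X,1)-\Psi(1,e^X)+\Psi(1,1)\big).
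$$
Since $\Psi$ is bilinear, this equals $-\Psi(X,X)+O(X^3)$. So the Laplacian in $X$ acts only on the two inserted matrices, and everywhere else we may put $X=0$. We get $-2\sum_T\Psi(T,T)$. By \eqref{eq:casimir}, this is twice the product of traces for $\Gamma_v$.
\end{proof}

Now fix a loop $\gamma\in\Gamma$ and points $p_1,\ldots,p_n$ on it, distinct from the crossings. Suppose that we are given a local orientation $\sigma$ of $\RP^2$ along $\gamma$ that is reversed at each $p_i$ and is continuous elsewhere. For any other point $p\in\gamma$ that is not a crossing, put
$$
\cE(p):=\<\Gamma\>_{P\cup\{p^L\}}-\<\Gamma\>_{P\cup\{p^R\}},
$$
where $p^L$ and $p^R$ are points just to the left and to the right of $p$ with respect to $\sigma$. Denote by $p_i^-$ a point just before $p_i$.

Let $y$ be a passage of $\gamma$ through a crossing $v(y)$. A self-crossing of $\gamma$ gives two passages. Put $\sigma_y=1$ if the direction of $\gamma$ at $y$, followed by the direction of the other branch, is a positive basis for $\sigma(y)$. Otherwise put $\sigma_y=-1$.

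\begin{proposition}\label{prop:loop}
We have
$$
\sum_{i=1}^n\cE(p_i^-)=\sum_y\sigma_y\<\Gamma_{v(y)}\>_P .
$$
The two passages $y,y'$ through a self-crossing give equal terms if $\sigma(y')=-\sigma(y)$, and they cancel if $\sigma(y')=\sigma(y)$.
\end{proposition}

\begin{proof}
The function $\cE$ is locally constant. At $p_i$ it changes sign, so it jumps by $-2\cE(p_i^-)$. At a passage $y$ it jumps by $2\sigma_y\<\Gamma_{v(y)}\>_P$, by Lemma~\ref{lem:MM}. The jumps around $\gamma$ add up to zero. The last claim holds because exchanging the two branches reverses the basis.
\end{proof}

\section{Invariance}\label{section:invariance}

We join two generic configurations by a path and show that the sum \eqref{eq:Z} never jumps. In Section~\ref{subsection:limits} we list the possible limits of the counted curves, and in Section~\ref{subsection:walls} we compute the jumps. Section~\ref{subsection:genus} deals with the logarithm \eqref{eq:log}.

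\subsection{Generic paths}\label{subsection:limits}

We need three classical facts. Consider an irreducible family of reduced plane curves of degree $d$ with $\chi(\cO_{\tC})=\chi$.
\begin{itemize}
\item[(F1)] Its dimension is at most $3d-\chi$. In the case of equality its general member is nodal \cite{Har86}.
\item[(F2)] If its dimension is $3d-\chi-1$, then for its general member $f$ is an immersion, except possibly for one ordinary cusp \cite[Theorem~1.4]{DH88}.
\item[(F3)] The nodes of a nodal plane curve can be smoothed independently. The nearby curves that keep a given set of nodes form a smooth germ, whose tangent space is given by the forms vanishing at those nodes \cite{Har86}.
\end{itemize}

The space of configurations is connected and is the real locus of $(\CP^2)^{k+2l}$ for a suitable real structure. So we can choose a piecewise algebraic path $\bx(t)$ that avoids any given subvariety of codimension $2$ and is transversal to finitely many given hypersurfaces. We apply this to the images of the varieties of curves with points on them. Then a curve through $n$ points of $\bx(t)$ moves in an equigeneric family of dimension at least $n-1$. If that dimension is $n-1$, the curve and the points on it are general. All but finitely many configurations on the path are generic, and \eqref{eq:Z} is constant between the exceptional ones. Let $t_0$ be an exceptional value.

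A \emph{wall curve} is a triple $(C,\Sigma,I)$, where $(C,\Sigma)$ is an oriented curve of degree $d$ through the marked points of $\bx(t_0)$, such that
$$
|I|+2l=3d-\chi+1
$$
and exactly one circle $\gamma$ is even. By (F1) and the choice of the path, a wall curve is nodal, its marked points are general, and it misses the free points.

\begin{lemma}\label{lem:limits}
Let $(C_t,\Sigma_t)\in\cC_d(\bx(t),I')$ be a continuous branch, defined on one side of $t_0$. As $t\to t_0$, one of the following happens.
\begin{itemize}
\item[(A)] The branch converges in $\cM$ to a point as in Lemma~\ref{lem:jacobian}. This point is isolated in its fiber of $\ev$, and the limit curve misses the free points.
\item[(B1)] It converges to a wall curve with $I=I'\cup\{i\}$, and $x_i$ lies on $\gamma$.
\item[(B2)] It converges to a wall curve with $I=I'$, and $\Sigma_t$ is obtained from $\Sigma$ by the modification (b) at a crossing of $\Gamma$.
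\end{itemize}
\end{lemma}

\begin{proof}
Put $\chi'=\chi(\Sigma_t)$ and $n=3d-\chi'$, and let $C$ be the limit cycle. Suppose that an irreducible curve of degree $d_0$ and genus $g_0$ degenerates to a cycle with $r$ distinct components, of degrees $d_j$ and geometric genera $g_j$. Then $\sum g_j\le g_0$. So the number of parameters $3d_0+g_0-1$ drops by at least $3(d_0-\sum d_j)+r-1$. If the limits of two components of $C_t$ have a common component, it drops by at least $2$ more. Since $C$ passes through $n$ points, the total drop is at most $1$. Hence $C$ is reduced, and $\chi(\cO_{\tC})$ equals $\chi'$ or $\chi'+1$.

In the first case the family is equigeneric, so the normalizations converge to $\tC$. If $C$ contains a free point, we are in case (B1). Otherwise we are in case (A), by (F1) and (F2). Indeed, a marked cusp occurs only in codimension $2$, and so does a fiber of positive dimension of a dominant map between varieties of equal dimension.

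In the second case $C$ is nodal, its marked points are smooth points, and $C_t$ is obtained by smoothing exactly one node. This node is real. Suppose that it is solitary. Then conjugation acts on the vanishing cycle either freely or trivially. The first is impossible, since $\tC_t(\R)$ separates $\Sigma_t$ from $\overline\Sigma_t$. In the second case the vanishing cycle is a contractible boundary circle without marked points. It is even, which is also impossible. So the node is a crossing of two real branches, and $\Sigma_t$ is obtained by attaching a band to a half $\Sigma$ of $\tC$. The band either splits one circle into two odd circles, or merges two circles into an odd one. In both cases exactly one circle of $\Sigma$ is even, and we are in case (B2).
\end{proof}

\subsection{Wall-crossing}\label{subsection:walls}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We group the branches according to their limits. For a limit of type (A), the weight $2^{\frac{b-\chi}{2}}\<\Gamma\>$ is the same for all nearby curves. By Lemma~\ref{lem:jacobian}, the sum of their signs is the local degree of $\ev$, on both sides of $t_0$. So these branches cause no jump.

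Fix a wall curve $(C,\Sigma,I)$, and let $P$ be its set of free points. Choose an orientation $\sigma$ of $K_\R$ over $\gamma$. This is the same as a local orientation of $\RP^2$ along $\gamma$ that is reversed at the marked points.

\emph{Step 1: the section $\rho$.} One irreducible component $C_1$ carries one more marked point than it has parameters, and every other component carries exactly as many. Any other distribution occurs only in codimension $2$. Since the points are general, $H^0(\cN(-\bp))=0$. So $H^1(K)=0$, and $H^0(K)$ is spanned by a section $\rho$ supported on $\tC_1$. We take $\rho$ positive in $\lambda(K)$. On each component $\chi(K)$ has the parity of the number of even circles, so $\gamma\subset\tC_1$.

We view $\rho$ as a $2$-form along the curve, with simple poles at $\bp$. Let $\dot p$ be the velocity of the marked point $p$ at $t_0$, and put
$$
\ell:=\sum_{p\in\bp}\Res_p\rho(\dot p,df).
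$$
This is the Serre pairing of $\rho$ with the class of the velocities in the cokernel of \eqref{eq:evaluation}. It is non-zero, because the path is transversal to the wall. Reversing the path if necessary, we assume that $\ell>0$.

Apply the modification (a) at a marked point of $\gamma$, or the modification (b) at a crossing. In (b) both fibers of $K$ are the fiber of $K_{\CP^2}$ at the crossing. We claim that $\phi(\rho)\ne0$. By Serre duality this means that no non-zero section of a certain line bundle vanishes at a certain set of marked points of $\tC_1$. In case (a) the bundle is $\cN$, and we omit the point $y$. In case (b) with $y'\notin\tC_1$ it is $\cN(y)$. In case (b) with $y'\in\tC_1$ it is $\omega\otimes f^*K_{\CP^2}^{-1}$ on $\tC_1$ with $y$ and $y'$ identified. In each case the curve is irreducible, and the number of general points equals the dimension of the space of sections. This proves the claim.

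By (F3) and the implicit function theorem, each of these modifications gives exactly one family of curves through the required points of $\bx(t)$, for $t$ near $t_0$. By Lemma~\ref{lem:limits}, all branches that tend to our wall curve lie in these families. Their curves have the same number $m$ of solitary nodes as $C$. We compute the jumps in units of $(-1)^m2^{\frac{b-\chi}{2}}$, where $b$ and $\chi$ refer to the wall curve.

\emph{Step 2: a point becomes free.} Let $x_i$ be a marked point on $\gamma$. Choose coordinates at $x_i$ in which $\gamma$ is the positively oriented $z_1$-axis, and write
$$
\rho=\left(\frac{R}{z_1}+\cdots\right)dz_1\wedge dz_2 .
$$
Let $\sigma^-=\pm1$ compare $\sigma(x_i^-)$ with $dz_1\wedge dz_2$. Just after $x_i$ the orientation is $-\sigma^-$. By Lemma~\ref{lem:modification}, the curves through the other marked points have $\sgn K=-\sigma^-\sign R$, on both sides of $t_0$.

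Their first order variation is a section $\xi$ of $\cN$ that agrees with $\dot p$ at all marked points except $x_i$. Let $\nu$ be the $z_2$-component of $\dot x_i-\xi(x_i)$. The residue theorem for $\rho(\xi,df)$ gives $\ell=-R\nu$. So the free point $x_i$ crosses $\gamma$ in the direction $-\sign R$ of the $z_2$-axis. The weight $2^{\frac{b-\chi}{2}}$ is that of the wall curve. The jump is therefore
$$
\sigma^-\big(\<\Gamma\>_{P\cup\{z_2>0\}}-\<\Gamma\>_{P\cup\{z_2<0\}}\big)=\cE(x_i^-),
$$
where the subscripts show on which side of $\gamma$ the point $x_i$ lies.

\emph{Step 3: a crossing is smoothed.} Let $y\in\gamma$ and $y'$ be the two preimages of a crossing $v$, as in (b). Choose coordinates at $v$ in which the branches through $y$ and $y'$ are the positively oriented $z_1$- and $z_2$-axes. Write
$$
\rho(y)=\rho_1\,dz_1\wedge dz_2,\qquad\rho(y')=\rho_2\,dz_1\wedge dz_2 .
$$
After a change of coordinates depending on $t$, the family of curves is $z_1z_2=-\tau(t)$ near $v$. The half $\Sigma$ acquires a band exactly when $\tau>0$, and then $\Gamma$ becomes $\Gamma_v$. By Lemma~\ref{lem:modification}, these curves have $\sgn K=\sigma_y\sign(\rho_1-\rho_2)$.

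Their first order variation $\xi$ agrees with $\dot p$ at all marked points. It has the polar parts $-\frac{\dot\tau}{z_1}\partial_{z_2}$ at $y$ and $-\frac{\dot\tau}{z_2}\partial_{z_1}$ at $y'$, and no other poles. The residue theorem for $\rho(\xi,df)$ gives
$$
\ell+\dot\tau(\rho_1-\rho_2)=0 .
$$
So the curves exist on the side of $t_0$ where $\sign(t-t_0)=-\sign(\rho_1-\rho_2)$.

The band lowers $\chi$ by $1$. If $y'\notin\gamma$, it also lowers $b$ by $1$, and the jump is $-\sigma_y\<\Gamma_v\>_P$. If $y'\in\gamma$ and $\sigma(y')=-\sigma(y)$, it raises $b$ by $1$, and the jump is $-2\sigma_y\<\Gamma_v\>_P$. A self-crossing with $\sigma(y')=\sigma(y)$ gives no counted curve.

\emph{Step 4: the sum.} By the last statement of Proposition~\ref{prop:loop}, the jumps of Step~3 add up to $-\sum_y\sigma_y\<\Gamma_{v(y)}\>_P$, where $y$ runs over all passages of $\gamma$ through crossings. The total jump at our wall curve is
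$$
\sum_{x_i\in\gamma}\cE(x_i^-)-\sum_y\sigma_y\<\Gamma_{v(y)}\>_P .
$$
It vanishes by Proposition~\ref{prop:loop}. The theorem is proved.
\end{proof}

\subsection{Genus expansion}\label{subsection:genus}

\begin{proof}[Proof of Theorem~\ref{thm:genus} and Corollary~\ref{cor:bound}]
Fix a generic configuration. Attach a variable $s_i$ to each real point and a variable $t_j$ to each pair, with $s_i^2=t_j^2=0$. We substitute $s=\sum s_i$ and $t=\sum t_j$ in \eqref{eq:log}. By Theorem~\ref{thm:main}, the series under the logarithm becomes the sum of the expressions \eqref{eq:Z} over all sub-configurations.

The operator $\exp(\sum s_i\Delta_i)$, followed by evaluation at $0$, is a formal Gaussian integral over matrices $X_i\in\mathfrak u(N)$. Signs and powers of two are multiplicative over irreducible components. So our series is the Gaussian integral of the exponential of
$$
-\log\det\frac{1+\Ad_A}{2}+\sum_{(C,\Sigma)\ \text{irreducible}}\epsilon\,2^{\frac{b-\chi}{2}}q^d\prod_{\text{marked}}s_i\prod_{\text{marked}}t_j\prod_{\gamma\in\Gamma}\tr\hol_\gamma .
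$$
Here each loop is pushed off its marked points. It does not matter how, since $s_i^2=0$.

By Wick's theorem, the logarithm is a sum over connected Feynman diagrams. A vertex is either an irreducible curve or a product of two traces coming from \eqref{eq:double trace}. The edges correspond to the free points. Replace each curve by its surface $\Sigma$, each product of two traces by an annulus, and each edge by a band. We get a connected oriented surface with non-empty boundary. Its Euler characteristic is $3d-k-2l=1-g$. By \eqref{eq:casimir}, the power of $N$ is the number of its boundary circles. This proves the first claim of the theorem.

If $g=0$, the surface is a disc, so the diagram is a tree of discs. Suppose that it has an edge, and consider a leaf. The leaf contributes the part of $\tr\hol_\gamma$ that is linear in the $X_i$. This part changes sign when $\Sigma$ is replaced by $\overline\Sigma$, while $\epsilon=(-1)^m$ does not. So all such diagrams cancel. There remain the rational curves through all the points, each counted twice with the sign $(-1)^m$. Every real rational curve through these points occurs. Indeed, $k+d$ is odd, so $\tC(\R)$ is non-empty and is an odd circle. This proves the second claim.

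If $k=0$, there are no edges, and a circle is odd exactly when it is non-contractible. This gives the corollary.
\end{proof}

\section{Lower bounds}\label{section:values}

In this section we prove Theorem~\ref{thm:values}. We move the points close to a conic without real points and find all the curves. This degeneration was used in genus $0$ in \cite{Wel07,Bru15}. For our values of $d$, $g$ and $b$ it can be analysed directly.

\subsection{The limit curves}

Let $Q$ be a positive definite quadratic form. Blow up $\{Q=0\}\times\{0\}$ in $\CP^2\times\mathbb C$. The fiber over $t\ne0$ is $\CP^2$. The fiber over $0$ is the union of $\CP^2$ and a Hirzebruch surface $Y$ without real points. They are glued along the conic $B$, and $B^2=-4$ on $Y$. The surface $Y\setminus B$ is a line bundle over the conic, with fiber coordinate $w=Q/t$. Let $\varphi$ be the class of a fiber and $H=B+4\varphi$ the class of $\{w=0\}$.

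The linear system $|aH+b\varphi|$ is very ample of dimension $l$. Its smooth members $D$ have genus $(a-1)(2a+b-1)$, and
$$
D\cdot B=b,\qquad D^2=4a^2+2ab .
$$
Choose $l$ general pairs of conjugate points in $Y$. For each of the $2^l$ ways of picking one point from every pair, there is a unique member $D$ through the chosen points. It is a general member. So it is smooth and transversal to $\overline D$ and to $B$, and the points of $D\cap B$ are general. Join each of these $b$ points to its conjugate by a real line in $\CP^2$. Let $C_0(D)$ be the union of $D$, $\overline D$ and the lines. Its half consists of $D$ and the $b$ half-lines that meet $D$.

For each $j<2a$ fix a real complement to the multiples of $Q$ in the forms of degree $d-2j$. For $t\ne0$, every form of degree $d$ is uniquely a sum
$$
\sum_{j<2a}t^{2a-j}Q^jF_j+Q^{2a}G,
$$
where $F_j$ lies in the chosen complement and $\deg G=b$. This expression extends to a section of a line bundle on the blow-up. At $t=0$ it restricts to $G$ on $\CP^2$, and to the section
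$$
\Phi=\sum_{j<2a}w^jF_j+w^{2a}G
$$
of $2(aH+b\varphi)$ on $Y$.

\subsection{Proof of Theorem~\ref{thm:values}}

Take generic configurations in the fibers over small real $t$ that tend to the chosen pairs.

\emph{Step 1: every limit is one of the curves $C_0(D)$.} Let $(C_t,\Sigma_t)$ be a sequence of curves as in Corollary~\ref{cor:bound}, with $t\to0$. After rescaling and passing to a subsequence, their coordinates converge to a non-zero vector $(F_j,G)$.

Suppose that $G\ne0$. Then $C_t$ tends to $\{Q^{2a}G=0\}$ in $\CP^2$. Every real line meets each of the $b$ non-contractible loops of $C_t$. So a real line that is not contained in $\{G=0\}$ meets it in $b$ real points, counted with multiplicity, and therefore nowhere else. It follows that the real line through any non-real point of $\{G=0\}$ is a component. Thus $G$ is a product of real linear forms, and it is not divisible by $Q$. Hence $\Phi\ne0$, whether or not $G$ vanishes.

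There are no real points near $Y$. So there $C_t$ is the sum of the complex curve $f(\Sigma_t)$ and its conjugate. Passing to a subsequence again, we see that the divisor of $\Phi$ on $Y\setminus B$ is $D+\overline D$, where $D$ contains one point from each pair. Let $2a'\le2a$ be the degree of $\Phi$ in $w$. The closure of $D$ has the class $a'H+(d-4a')\varphi$, so
$$
D+(a-a')B\in|aH+b\varphi| .
$$
The only member through the $l$ points is smooth and irreducible. Hence $a'=a$, and $D$ is one of our curves. Then $G|_B$ is non-zero and vanishes on $(D+\overline D)\cap B$. So $G$ is the product of our $b$ lines.

\emph{Step 2: each $C_0(D)$ deforms uniquely.} Away from $B$ the curve $C_0(D)$ has
$$
D^2+\binom b2=\binom{d-1}{2}-g
$$
nodes, and the nearby curves are smooth near $B$. So a nearby curve has genus $g$ exactly when all these nodes persist. Together with the $2l$ points this gives $\binom{d+2}{2}-1$ equations. We check that their linearizations are independent.

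Let a vector $(F'_j,G')$, with restriction $\Phi'$ to $Y$, vanish at all the nodes and points. Then $\Phi'|_D$ vanishes on $D\cap\overline D$. So it is a section of $\cO_D(D)$ that vanishes at the $l$ chosen points. Since $H^1(\cO_Y)=0$ and $D$ is the only member through these points, we have
\begin{equation}\label{eq:rigid}
H^0\big(\cO_D(D)(-\text{chosen points})\big)=0 .
\end{equation}
Hence $\Phi'$ vanishes on $D$, and in the same way on $\overline D$. After subtracting a multiple of $(F_j,G)$ we may assume that $\Phi'=0$. Then $F'_j=0$ and $G'=QG''$ with $\deg G''=b-2$. The form $G''$ vanishes at $b-1$ points of each of the $b$ lines, so it is zero.

By the implicit function theorem, there is exactly one curve of genus $g$ near $C_0(D)$ through the configuration. It is real by uniqueness. Its normalization is obtained by smoothing the $2b$ points on $B$. So it is irreducible and dividing, its real part consists of $b$ loops close to lines, and it has no solitary nodes.

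\emph{Step 3: the signs.} The bundle $K$ extends to $t=0$, if we replace $K_{\CP^2}$ by the relative dualizing sheaf of the blow-up. On each line it has degree $(K_{\CP^2}+B)\cdot(\text{line})=-1$. Its restriction to $D$, twisted down by the nodes, is $K_Y|_D$ twisted up by the chosen points. This bundle is Serre dual to the one in \eqref{eq:rigid} and has Euler characteristic $0$, so it is acyclic. By Lemma~\ref{lem:orientation}, $\sgn K=1$ for small $t$. Since $m=0$, we get $\epsilon=1$.

Thus there are exactly $2^l$ oriented curves, all with the sign $1$. They form $2^{l-1}$ real curves. The theorem now follows from Corollary~\ref{cor:bound}. \qed

\end{document}
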